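# Nearly Tight Logarithmic Approximation for Tollbooth Pricing on General Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vendor prices the edges of an undirected network. Each buyer purchases a cheapest path between her two vertices if it fits her budget, and the vendor maximizes revenue. For $m$ edges and $n$ buyers, a uniform price gives an $O(\log m+\log n)$-approximation. Polylogarithmic guarantees in terms of the network alone have been published only for special graphs, such as trees, cactus graphs and grids of constant width.

We determine the approximability of the problem on general graphs up to lower-order factors. We give a deterministic polynomial time $O(\log m\,(\log\log m)^4)$-approximation algorithm for every graph and any number of buyers. We also show that a ratio of $(\log m)^{1-\varepsilon}$ is impossible unless NP has randomized quasi-polynomial time algorithms, even with maximum degree four and at most $m^2$ buyers.

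## 1 Introduction

In envy-free pricing with unlimited supply, a vendor posts one price per good. Each buyer then takes a set of goods that maximizes her valuation minus its price. The vendor knows the valuations and wants to collect as much as possible.

The tollbooth problem is the case where the goods are road sections and each buyer wants to travel between two cities. Guruswami et al. [15] introduced it on trees, where every buyer has one possible route. Turko and Byrka [18] took the first step to networks with cycles, where the routes depend on the prices. They asked how far sublogarithmic guarantees extend. In this work the network is an arbitrary graph.

### 1.1 Related work

On paths, Grandoni and Rothvoß [14] gave a polynomial time approximation scheme. On trees, the problem is APX-hard [15], and Gamzu and Segev [12] achieved a ratio of $O(\log m/\log\log m)$. Turko and Byrka [18] obtained the same ratio on cactus graphs. Constantinescu, Turko and Wattenhofer [9] observed that guarantees depending only on the network were missing beyond these classes. They proved a ratio of $O(\log m)$ for grids of constant width.

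For general graphs, a result of Balcan, Blum and Mansour [3] shows that a uniform price is an $O(\log m+\log n)$-approximation. The second term is necessary for this method. Consider a star whose $i$-th edge is wanted by $2^{m-i}$ buyers with budget $2^i$. There, every uniform price loses a factor of $\Omega(m)$.

Stronger lower bounds are known when buyers want arbitrary bundles. Demaine et al. [10] proved conditional logarithmic hardness. Chalermsook, Laekhanukit and Nanongkai [8] proved hardness $m^{1/2-\varepsilon}$ for $m$ goods under the Exponential Time Hypothesis. A guarantee polylogarithmic in $m$ must therefore use the structure of shortest paths.

### 1.2 Our results

**Theorem 1.** *The tollbooth problem on arbitrary undirected graphs has a deterministic polynomial time algorithm with approximation ratio $O(\log m\,(\log\log m)^4)$. The running time stays polynomial when identical buyers are given with multiplicities in binary.*

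This is within a factor of $(\log\log m)^{O(1)}$ of the guarantees in [12, 18] for trees and cactus graphs. The exponent of $\log m$ is optimal.

**Theorem 2.** *Let $\varepsilon>0$. Unless every problem in NP has a bounded-error randomized algorithm running in quasi-polynomial time, the tollbooth problem has no polynomial time $(\log m)^{1-\varepsilon}$-approximation algorithm. This holds even for graphs of maximum degree four with $n\le m^2$ buyers.*

The approximation threshold on general graphs is thus $(\log m)^{1\pm o(1)}$, whether the number of buyers is polynomial or unrestricted. In the polynomial case, Theorem 2 shows that a uniform price is already nearly optimal among efficient algorithms.

### 1.3 Model and preliminaries

An instance consists of a simple graph $G=(V,E)$ with $N$ vertices and $m$ edges, and a multiset of buyers. A buyer is a triple $(u,v,b)$ with **endpoints** $u\ne v$ and **budget** $b>0$. The largest budget is $b_{\max}$. Nonnegative edge prices $p$ define a shortest-path distance $d$. The buyer pays $d(u,v)$ if $d(u,v)\le b$, and nothing otherwise. The total payment is $\operatorname{rev}(p)$. An edge or path of price zero is **free**.

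Components of $G$ can be priced separately. In Sections 2–5 we therefore assume that $G$ is connected, so $N\le m+1$.

The neighbors of a vertex set are always taken outside the set. For $K\subseteq V$, we write $\partial K$ for its set of neighbors and $E(K)$ for the set of edges with an end in $K$. Let $G_K$ be the graph $(K\cup\partial K,E(K))$. Logarithms are binary.

Put $\delta=1/432$. Let $k$ be the least positive integer such that
$$(511/512)^k\le \eta/2,\qquad\text{where }\eta=\frac{\delta}{k\lceil\log N\rceil+1}.$$
Then $k=O(\log\log N)$. We prove Theorem 1 with ratio $O(k^4\log N)$.

### 1.4 Overview of techniques

As in [12, 18], the algorithm decomposes the graph recursively, builds a few candidate solutions and returns the best one. From these works we also take the idea of switching off a random half of the local solutions, so that a buyer is charged near only one endpoint.

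**Decomposing the graph:** General graphs have no small balanced separators. We split along separators of size at most $k$ for as long as possible. The parts that remain may be large, but they are highly connected.

**Counting price scales:** Optimal prices may use far more than $\log N$ scales. We assign payments to local objects, called items, so that the item of the $r$-th largest value needs only $O(k\log(kr))$ scales. The tool is the ball-doubling argument familiar from metric embeddings [6].

**Collecting at all depths at once:** Treating each depth separately would now lose $\log^2N$. We avoid this by keeping a free connected backbone that misses most vertices of each highly connected part. Known packings of connected dominating sets [7] give such a backbone at connectivity $\Omega(\log N)$. We show that $O(\log\log N)$ suffices if each vertex has to be reached only with constant probability.

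**Hardness:** We build many trees, each able to earn revenue at a nearly logarithmic number of scales. Trees representing incompatible conjunctions are made to cross. The random wiring and the analysis of detours follow ideas used for edge-disjoint paths [1, 2]. Our buyers may share edges freely, so disjointness has to be recovered from the prices.

## 2 Graph decomposition

### 2.1 The tree of highly connected bags

In a tree decomposition, the intersection of two adjacent bags is an **adhesion set**. The **torso** of a vertex set $\beta$ is the graph on $\beta$ in which two vertices are adjacent if some path with no inner vertex in $\beta$ joins them.

**Lemma 3.** *In polynomial time one can find a tree decomposition of $G$ with at most $N^2$ bags and with adhesion sets of size at most $k$, such that no torso of a bag can be disconnected by deleting at most $k$ vertices.*

### 2.2 Balanced decomposition

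**Definition 4.** A **decomposition** of $G$ is a finite rooted tree of connected vertex sets, called **pieces**, with root $V$. Each piece $K$ has a possibly empty set $X_K\subseteq K$ of **own vertices**. Its children are the components of $G[K\setminus X_K]$. The **items** of $K$ are its children and its own vertices.

The **local graph** $H_K$ has vertex set $Z_K=X_K\cup\partial K$. Two of its vertices are adjacent if they are adjacent in $G_K$ or both lie in $\partial A$ for some child $A$.

We distinguish pieces of different depths even if they are equal as sets. We treat an own vertex as a one-element set when convenient.

Every vertex is an own vertex of exactly one piece. For a child $A$ of $K$ we have $\partial A\subseteq Z_K$, so $\partial K$ consists of own vertices of proper ancestors of $K$. In particular, pieces of the same depth are disjoint and nonadjacent. Both $G_K$ and $H_K$ are connected.

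**Lemma 5.** *In polynomial time one can find a decomposition of depth $O(\log N)$ in which every piece $K$ has $|\partial K|\le2k$. Moreover, for every $K$ one can find a nonempty set $Y_K$ with $\partial K\subseteq Y_K\subseteq Z_K$ and $|Y_K|\le6k$ such that:*

1. *every nonempty subset of $Z_K\setminus Y_K$ has more than $k$ neighbors in $H_K$;*
2. *every child $A$ with $\partial A\not\subseteq Y_K$ has $|\partial A|\le k$.*

Both lemmas are proved in Appendix A.1. We fix this decomposition for the rest of the algorithm.

## 3 Tolls on a single piece

A **toll on** $K$ is a price vector that vanishes outside $E(K)$. It is **transparent for** $K$ if any two vertices of $\partial K$ are joined by a free path in $G_K$. A vertex $u\in K$ **separates** $K$ if $\partial K$ meets more than one component of $G_K-u$.

For each piece $K\ne V$, fix a subtree of $G_K$ that contains $\partial K$ and has all its leaves in $\partial K$. We call it the **spine** of $K$. It has fewer than $2k$ branching vertices. These and the vertices of $\partial K$ cut it into fewer than $4k$ paths, called **segments**. Every vertex that separates $K$ lies on the spine.

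### 3.1 Flat tolls

The **flat toll** $(R,x)$ assigns price $x$ to the edges with exactly one end in $R$, and zero to all others. If $R$ is connected, the distance from any $u\in R$ to any $v\notin R$ is $x$. If moreover $R\cup\{v\}$ lies in a piece $K$, this distance is attained inside $K$.

Nonseparating vertices can be charged without disturbing through traffic. The next lemma is proved in Appendix A.2.

**Lemma 6.** *For each piece $K\neq V$ one can find in polynomial time at most $10k$ sets $R\subseteq K$ that cover all vertices of $K$ not separating $K$. For each such set, the flat toll $(R,x)$ is transparent for $K$, and it puts every $u\in R$ at distance exactly $x$ from every $v\notin K$.*

### 3.2 Corridors

Consider a segment of a piece $I$, oriented from $s$ to $s'$. Let $z_1,z_2,\dots$ be those of its inner vertices that separate $I$, in order. Let $F_i$ and $F'_i$ be the components of $G_I-z_i$ containing $s$ and $s'$.

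The spine minus $z_i$ has two components. Hence $F_i\ne F_i'$, and these two sets split $\partial I$ in the same way for every $i$. Also $F_i\cup\{z_i\}\subseteq F_{i+1}$.

**Definition 7.** For an index $t$, the **corridor** ending at $z_t$ is $R=I\setminus(F_1\cup F'_t)$. Every edge leaving $R$ is either a **front edge**, joining $z_1$ to $F_1$, or a **back edge**, joining $z_t$ to $F'_t$.

Given $0=x_0\le x_1\le\dots\le x_t\le b_{\max}$, the **corridor toll** assigns price $x_i-x_{i-1}$ to the edges between $z_i$ and $F_i$, for each $i\le t$. Back edges cost $b_{\max}+1$, and all other edges are free.

For $U\supseteq I$, a buyer is **$U$-eligible** if one of her endpoints is some $z_i$ with $i\le t$, and the other can be reached from $z_1$ by a path that starts with a front edge and continues in $U\setminus R$.

**Lemma 8.** *Under a corridor toll, a $U$-eligible buyer at $z_i$ has distance $x_i$, attained inside $U$. If $z_t$ does not separate the parent $K$ of $I$, the toll is transparent for $K$.*

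The proof is in Appendix A.2. Choosing $x_1\le\dots\le x_t$ to maximize revenue from the $U$-eligible buyers is a rooted instance on a path [15]. Each $x_i$ can be rounded up to the nearest budget without loss. Dynamic programming over the pairs $(i,x_i)$ therefore finds the optimum.

### 3.3 The menu

The algorithm computes a polynomial-size **menu**, consisting of the zero vector and the following tolls:

- all flat tolls $(R,x)$, where $x$ is a budget and $R$ is an item or a set from Lemma 6;
- for every corridor of every piece $I$ with parent $K$, an optimal toll for the $K$-eligible buyers and one for the $V$-eligible buyers.

Restricting flat tolls to budgets loses nothing below. If a group of buyers pays $x$ under $(R,x)$, then $x$ can be raised to their smallest budget.

**Definition 9.** For a piece $K$, define three maxima over the menu tolls that are tolls on $K$:

- $\operatorname{val}(K)$ is the largest revenue from buyers with an endpoint in $K$.
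- $\operatorname{tr}(K)$ is the same maximum, restricted to tolls transparent for $K$.
- $\operatorname{in}(K)$ is the largest revenue from buyers who, under the toll, have a shortest path inside $K$.

For an own vertex $z$, let $\operatorname{val}(z)$ be the largest revenue of a flat toll $(\{z\},x)$ from buyers with endpoint $z$. Sort the items of each piece by nonincreasing $\operatorname{val}$. The position of an item $I$ in this order is its **rank** $r(I)$.

## 4 Bounding the optimal revenue

Let $\Lambda=300k^2$.

**Lemma 10.** *Every price vector $p$ satisfies*
$$\operatorname{rev}(p)\le O(k)\sum_K\ \sum_{\substack{I\text{ item of }K\\ r(I)>2\Lambda}}\operatorname{val}(I)\log r(I)\;+\;O(k^4)\sum_K\bigl(\operatorname{in}(K)+\operatorname{tr}(K)\bigr).$$

This section proves the lemma. Let $d$ be the distance under $p$, and discard the buyers with $d(u,v)>b$. Designate one shortest path for each pair of vertices, so that subpaths of designated paths are designated. This can be done by adding an infinitesimal multiple of $2^i$ to the price of the $i$-th edge.

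### 4.1 Splitting the payments

The **ports** of an item $I$ are the vertices of $\partial I$ if $I$ is a piece. An own vertex is its own single port. Thus every item has at most $2k$ ports.

Consider a buyer $(u,v,b)$ with designated path $P$. Let $I_0=u,I_1,\dots,I_{h+1}$ be the sequence in which each member is an item of the next, and $I_{h+1}$ is the deepest piece containing both endpoints. For $j\le h$, let $a_j$ be a port of $I_j$ nearest to $u$, and put $e_j=d(u,a_j)$. Since $v\notin I_j$, we have $e_j\le d(u,v)$.

Let $g$ be the largest index in $\{1,\dots,h\}$ such that $u$ separates $I_g$. Put $g=0$ if there is none. The endpoint $u$ generates two kinds of terms.

- **Corridor term.** Among the pieces containing $u$ that $u$ separates and $P$ leaves, let $I$ be the one of least depth. If it exists, charge $d(u,\partial I)$ to $I$, as an item of its parent. This amount lies between $e_g$ and $b$. If it does not exist, then $g=0$ and $e_g=0$.
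- **Exit terms.** For $g\le j<h$, charge $d(a_j,\partial I_{j+1})$ to $I_j$. This amount is at least $e_{j+1}-e_j$ and at most $e_j+e_{j+1}\le 2b$.

These terms sum to at least $e_h$. The endpoint $v$ generates terms in the same way. Let $a=a_h$, and let $a'$ be the corresponding port for $v$. They are ports of two different items of $I_{h+1}$.

The **crossing term** is $d(a,a')$, which is at most $3d(u,v)$. We charge it below to one of these two items. By the triangle inequality, all terms of the buyer together cover her payment.

### 4.2 Charges to a single item

Fix a piece $K$ and an item $I$ of $K$ of rank $r$.

**Crossing terms.** Give each pair consisting of an item $J$ of $K$ and one of its ports the weight $r(J)^{-2}$. The total weight is at most $4k$. Let $\mu(a,\rho)$ be the weight of the pairs whose port is within distance $\rho$ of $a$.

Consider a crossing term $D=d(a,a')>0$ in $K$. Name the ports so that $\mu(a,D/3)\le\mu(a',D/3)$, and charge the term to the item on the side of $a$. The two balls are disjoint, so $\mu(a,4D/3)\ge2\mu(a,D/3)$. Let $s$ be the integer with $2^s\le D/3<2^{s+1}$. Then
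$$\mu(a,2^{s+3})\ge2\mu(a,2^s).$$
For a port $a$ of $I$, the function $\mu(a,\cdot)$ takes values between $r^{-2}$ and $4k$. Hence at most $3\log(4kr^2)$ integers $s$ satisfy this inequality.

Now fix $a$ and $s$. The buyers concerned have one endpoint in $I$ and the other in $K\setminus I$. Their budgets are at least $2^s$, and each of their terms is at most $6\cdot2^s$. The flat toll $(I,2^s)$ shows that these terms sum to at most $6\min\{\operatorname{val}(I),\operatorname{in}(K)\}$.

**Exit terms.** All exit terms charged to $I$ through a fixed port $a$ equal $x=d(a,\partial K)$. Each buyer concerned has budget at least $x/2$. She has one endpoint outside $K$, and the other lies in $I$ and does not separate $K$.

The flat toll $(I,x/2)$ bounds the sum of these terms by $2\operatorname{val}(I)$. The tolls $(R,x/2)$ from Lemma 6 bound it by $20k\operatorname{tr}(K)$.

**Corridor terms.** Here $I$ is a piece. Call a term *inner* if its path $P$ lies in $K$, and *outer* otherwise. By the choice of $I$, the endpoint $u$ of an outer term does not separate $K$.

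We group the terms of each kind by the position of $u$ on the spine of $I$. Each branching vertex gets one group. Each segment gets two, according to the side of $u$ on which $P$ first reaches $\partial I$. This gives at most $20k$ groups. We claim that each has sum at most
$$\min\{\operatorname{val}(I),\ \operatorname{in}(K)+\operatorname{tr}(K)\}.$$

For a branching vertex $u$, use the flat toll $(\{u\},d(u,\partial I))$. Under it $P$ is a shortest path. For an outer group the toll is also transparent for $K$.

For a segment, orient it so that the paths of the group first reach $\partial I$ in $F_1$. Let $t$ be the largest index such that some term of the group has $u=z_t$, and let $R$ be the corridor ending at $z_t$. Let $x_i$ be the distance in $G_I$, under $p$, from $z_i$ to $\partial I\cap F_1$. These numbers are nondecreasing. A buyer of the group at $z_i$ satisfies $d(z_i,\partial I)\le x_i\le b$.

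Her path $P$ passes through $z_i,z_{i-1},\dots,z_1$ inside $R$ and then takes a front edge. It can return to $R$ only through $z_t$. If $i=t$, this is impossible because $P$ is simple. If $i<t$, it would give a designated $z_i$–$z_t$ path that leaves $R$. But the path of a group member at $z_t$ contains a designated $z_t$–$z_i$ path inside $R$, a contradiction.

So $P$ never returns to $R$. Hence the buyers of an inner group are $K$-eligible, and those of an outer group are $V$-eligible. For an outer group, $z_t$ does not separate $K$. Lemma 8 now proves the claim.

**Total.** The charges to $I$ sum to at most $O(k\log(2kr))\operatorname{val}(I)$. They also sum to at most
$$O(k\log(2kr))\operatorname{in}(K)+O(k^2)\operatorname{tr}(K).$$
Use the first bound when $r>2\Lambda$, and the second for the remaining $O(k^2)$ items of $K$. This proves Lemma 10. ∎

## 5 Constructing a global price assignment

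We now combine menu tolls into $O(\log N)$ candidate solutions. We describe them with randomness and remove it in Section 5.4. Let ALG be the largest expected revenue of a candidate.

There are two independent sources of randomness. The first is a family of pairwise independent fair coins, one for each piece and each vertex. The second is a random **sample** of vertices with two properties:

- each vertex is sampled with probability at most $\delta$;
- any $k$ given vertices are all missed with probability at most $\eta$.

Adding tolls never decreases a distance. To show that a buyer pays as much as she does under one of the tolls alone, it is therefore enough to exhibit a path of that cost.

### 5.1 Pieces of the same depth

**Lemma 11.** $\sum_K(\operatorname{in}(K)+\operatorname{tr}(K))\le O(\log N)\cdot\mathrm{ALG}$.

*Proof.* Fix a depth. The sets $E(K)$ of its pieces are disjoint. The first candidate adds up the tolls attaining $\operatorname{in}(K)$. A path inside $K$ is affected by only one of them, so the revenue is at least the sum of the values $\operatorname{in}(K)$ at this depth.

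The second candidate adds the toll attaining $\operatorname{tr}(K)$ whenever the coin of $K$ shows heads. Consider a buyer counted in $\operatorname{tr}(K)$. With probability at least $1/4$, the toll of $K$ is used and no other piece containing one of her endpoints has its toll used.

In that case, take her shortest path under the toll of $K$. By transparency, every passage through another tolled piece can be replaced with a free one. Each buyer is counted for at most two pieces. So the expected revenue is at least one eighth of the sum of the values $\operatorname{tr}(K)$ at this depth. There are $O(\log N)$ depths. ∎

### 5.2 Keeping a piece connected

The next two lemmas show that many items of a piece can be tolled together. The first handles own vertices and the second handles children. They are proved in Appendix A.3.

**Lemma 12.** *Let $Y_K\subseteq Y\subseteq Z_K$, and order $Z_K\setminus Y$ arbitrarily. From the sample one can compute in polynomial time a set $C$, called the **core**, such that $Y\subseteq C\subseteq Z_K$, the graph $H_K[C]$ is connected, and:*

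1. *each vertex of $Z_K$ is **reached**, meaning that it lies in $C$ or has an $H_K$-neighbor in $C$, with probability at least $1-\delta$;*
2. *every prefix of the order of length $j\ge24|Y|$ contains at most $j/4$ vertices of $C$ in expectation.*

**Lemma 13.** *Contract each child of $K$ to a vertex in $G_K$. Go through any list of distinct children, deleting a child whenever the graph stays connected. Then every prefix of the list of length $j\ge60k^2$ contains at least $j/(12k^2)$ deleted children.*

We turn these prefix bounds into revenue using summation by parts. Suppose that $w_1\ge w_2\ge\dots\ge0$, that all $y_i\ge0$, and that $y_1+\dots+y_j\ge cj$ for all $j\ge j_0$. Then
$$\sum_i w_iy_i\ge c\sum_{i\ge j_0}w_i.\tag{1}$$

### 5.3 Pieces of different depths

**Lemma 14.** *For every power of two $\tau$ with $1\le\tau\le N$,*
$$\sum_{K:\,|K|\ge\tau}\ \sum_{\substack{I\text{ item of }K\\ r(I)>\Lambda|K|/\tau}}\operatorname{val}(I)\le O(k^2)\cdot\mathrm{ALG}.$$

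*Proof.* Call a piece **large** if it has at least $\tau$ vertices, and **small** otherwise. Every vertex is an own vertex of a large piece or lies in a small child of a large piece. We build two candidates.

**Tolling own vertices.** For each large $K$, let $Y$ be the union of $Y_K$ and the sets $\partial A$ over all large children $A$. Then $|Y|\le8k|K|/\tau$. Order $Z_K\setminus Y$ by rank, and compute the core $C_K$ by Lemma 12. An own vertex $z$ of $K$ is **closed** if $z\notin C_K$ and its coin shows heads. The candidate adds up the flat tolls attaining $\operatorname{val}(z)$ over all closed vertices.

No core contains a closed vertex. Indeed, a vertex of $\partial K$ is an own vertex of some ancestor and is adjacent to a large child of that ancestor. It therefore lies in the ancestor's core.

By induction from the bottom, $C_K$ is connected in $G_K$ by paths avoiding closed vertices. An edge of $H_K[C_K]$ comes from an edge of $G_K$, a small child, or a large child $A$. Small children contain no closed vertex, and for a large child we use $\partial A\subseteq C_A$. Since $C_K$ and $C_A$ intersect, all cores lie in one component of $G$ minus the closed vertices. We call this component the **backbone**. Its edges are free.

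A reached vertex outside its core has a neighbor in the backbone. It is not in $Y$, so its $H_K$-edge to the core comes from an edge of $G$ or from a small child.

Consider a buyer $(z,v,b)$ counted in $\operatorname{val}(z)$. If $v$ is an own vertex of a large piece $K'$, put $y=v$. Otherwise $v$ lies in a small child of a large piece $K'$, and we let $y$ be a fixed neighbor of that child.

With probability at least $\Pr[z\notin C_K]-2\delta$, we have $z\notin C_K$, the vertex $z$ is reached in $K$, and $y$ is reached in $K'$. Given this, with probability at least $1/4$ the vertex $z$ is closed, and $y$ either equals $z$ or is not closed.

If $y=z$, the buyer steps from $z$ directly into the small child containing $v$. Otherwise $v$ lies in the backbone, and she steps from $z$ into the backbone. In both cases she pays exactly the toll of $z$.

Each buyer is counted at most twice, so the expected revenue is at least
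$$\frac18\sum_{K\text{ large}}\ \sum_{z\in X_K}\operatorname{val}(z)\max\{0,\Pr[z\notin C_K]-2\delta\}.$$
Apply (1) with $c=1/2$. The candidate collects $1/16$ of the total value of the own vertices of large pieces, apart from at most $25|Y|\le200k|K|/\tau$ vertices in each $K$.

**Tolling children.** In each large $K$, apply Lemma 13 to the small children in order of rank. A deleted child $I$ is **closed** if its coin shows heads. The candidate adds up the tolls attaining $\operatorname{val}(I)$ over all closed children. These children are pairwise disjoint and nonadjacent.

By the same induction, the sets $Z_K$ of all large pieces lie in one component of $G$ minus the closed children. This backbone is free. It also contains every small child of a large piece that is not closed.

Consider a buyer counted in $\operatorname{val}(I)$ for a deleted child $I$. With probability at least $1/4$, the child $I$ is closed and each of her endpoints lies in $I$ or in the backbone. Take her shortest path under the toll of $I$, and reroute each maximal part without edges of $E(I)$ through the backbone. Her payment is unchanged.

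The expected revenue is therefore at least one eighth of the total value of the deleted children. By (1), this is an $\Omega(k^{-2})$ fraction of the value of the small children, apart from at most $60k^2$ of them in each $K$.

**Counting.** A large piece $K$ has at most $|K|/\tau$ large children. Including these, the two candidates leave out at most $\Lambda|K|/\tau$ items of $K$. The remaining items have total value at least that of the items of rank greater than $\Lambda|K|/\tau$. ∎

### 5.4 Summing up

Consider an item of $K$ of rank $r>2\Lambda$. Since $r\le|K|$, the interval $(\Lambda|K|/r,\,|K|]$ lies in $[1,N]$. It contains at least $\lfloor\log(r/\Lambda)\rfloor=\Omega(\log r/\log k)$ powers of two. For each of them the item appears in the sum of Lemma 14. Summing over $\tau$ gives
$$\sum_K\sum_{r(I)>2\Lambda}\operatorname{val}(I)\log r(I)\le O(k^2\log k\,\log N)\cdot\mathrm{ALG}.$$
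Together with Lemmas 10 and 11, this yields $\operatorname{rev}(p)\le O(k^4\log N)\cdot\mathrm{ALG}$ for every $p$.

It remains to remove the randomness. Pairwise independent coins have a probability space of polynomial size. For the sample, give each vertex nine bits, and sample it if all nine equal one.

Naor and Naor [16] construct $\xi$-biased spaces on $9N$ bits in time polynomial in $N/\xi$. In such a space, every event on at most $9k$ bits has probability within $2^{9k}\xi$ of its probability under uniform bits. The choice $\xi=2^{-9k}\eta/2$ gives both required properties of the sample, and $1/\xi$ is polylogarithmic in $N$.

The algorithm enumerates both spaces and returns the best candidate. Multiplicities of buyers enter only through sums of payments, so they may be written in binary. This proves Theorem 1. ∎

## 6 Hardness of approximation

We use the following theorem of Samorodnitsky and Trevisan [17]. For every positive integer $f$ and every $\zeta>0$, SAT has a nonadaptive verifier with logarithmic randomness and $2f+f^2$ binary queries. It has completeness $1-\zeta$ and soundness $2^{-f^2}+\zeta$, and it accepts at most $2^{2f}$ answer patterns for each random string.

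**Lemma 15.** *Fix $0<\varepsilon<1/3$. For a SAT instance of size $s$, let $L$ be the least power of two with $L\ge(\log s)^{1/\varepsilon}$. In quasi-polynomial time one can either reject the instance correctly, or construct $M$ conjunctions over $t$ variables with the following properties.*

- *Each conjunction has at most $\ell=O(\log L)$ literals, on distinct variables, and $\log(Mt)=O(L^\varepsilon\log L)$.*
- *If the instance is satisfiable, some assignment satisfies an $\Omega(L^{-\varepsilon})$ fraction of the conjunctions.*
- *Otherwise, no assignment satisfies more than a $1/L$ fraction.*

The proof is in Appendix A.4. From now on, constants may depend on $\varepsilon$, and $L$ is large.

### 6.1 The instance

Put $q=L^3$. For each conjunction take a complete binary tree with $q^L$ leaves. Divide its levels of edges, from the bottom, into $L$ groups of $\log q$ levels. A leaf is then described by $L$ digits in base $q$, one for each group. We call the vertices of these trees **nodes**.

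Attach to each leaf a pendant path, called a **lane**. The lane has one inner vertex, called a **slot**, for each literal of the conjunction. It ends in a vertex called its **tip**. The resulting forest is the **frame**, and it has $\lambda=Mq^L$ lanes.

Two tips of the same tree are **partners of level $j$** if their leaves differ exactly in digit $j$. Let $\Gamma$ be the frame with an edge added between every two partners. This graph is used only in the analysis.

Each slot independently draws a uniform label from $\{1,\dots,Q\}$, where $Q=\lfloor q^L/(tL^2)\rfloor$. Slots with the same variable and the same label form a **junction**.

To obtain $G$ from the frame, replace each slot with a path. The two ends of this path are its **gates**, and each takes over one frame edge of the slot. Within a junction, the paths of positive literals are the rows of a plane grid, and those of negative literals are its columns. Each row shares one inner vertex with each column.

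As in the grid example of [13], a path inside the junction between the gates of a row meets every such path between the gates of a column. Gates have degree two, and $G$ has maximum degree at most four.

For each pair of partners of level $j$, create $q^{L-j}$ buyers with budget $q^j$. The total budget of each level is
$$W=\tfrac12\lambda(q-1)q^L.$$
We have $n\le\lambda q^L\le m^2$ and $\log m=\Theta(L\log L)$.

**Lemma 16.** *If the SAT instance is satisfiable, some prices have revenue $\Omega(L^{1-\varepsilon}W)$.*

*Proof.* Keep the trees and lanes of the satisfied conjunctions, and price all other edges at $q^L+1$. Each junction keeps only rows or only columns, so the kept trees are vertex-disjoint. In each of them, price the lowest level of edges in group $j$ at $q^j/4$, and make the other kept edges free. Partners of level $j$ are then at distance $(q+\dots+q^j)/2$, which lies in $[q^j/2,\,q^j]$. ∎

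### 6.2 Clusters

Now assume that the SAT instance is unsatisfiable. For $A\subseteq V(\Gamma)$, let $c(A)$ be the number of components of $\Gamma[A]$. Let $\kappa(A)$ be the number of slots in $A$ minus the number of junctions containing them.

**Lemma 17.** *For some $\gamma=O(L^\varepsilon\log L)$, both of the following hold with probability at least $0.9$.*

1. *Under any assignment of truth values to the junctions, at most $2\lambda/L$ lanes have all their literals true.*
2. *Every nonempty $A\subseteq V(\Gamma)$ with $|A|\le Q/2$ satisfies $\kappa(A)\le c(A)+\gamma|A|/\log(Q/|A|)$.*

The proof is in Appendix A.4. We assume both properties from now on.

The **size** of a vertex set of $G$ is the number of tips, nodes and gates in it. The whole graph has size $\lambda'\le(2\ell+3)\lambda$.

**Lemma 18.** *Consider disjoint connected vertex sets of $G$, each of size at most $\sigma\le Q/2$. The number of tips that lie in one of these sets together with at least three of their partners is at most*
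$$\frac{4\lambda}{L}+\frac{4\gamma\lambda'}{\log(Q/\sigma)}.$$

*Proof.* Fix one set $S$, and consider the partner graph on its tips. Let $X$ be the union of the components of this graph with at least four vertices. All tips of $S$ that we must count lie in $X$, so assume $X\ne\emptyset$.

Take a subtree $\Theta$ of $G[S]$ whose set of leaves is $X$. Let $A\subseteq V(\Gamma)$ consist of the tips and nodes of $\Theta$, and the slots with a gate in $\Theta$. Call a slot of $A$ **shared** if its junction contains another slot of $A$. There are at most $2\kappa(A)$ shared slots.

If $\Theta$ contains a gate, it contains both edges at that gate, and it continues inside the junction to another gate. So for every unshared slot of $A$, the tree $\Theta$ joins its two gates inside the junction.

Call a tip of $X$ **good** if all slots of its lane are in $A$ and unshared. Let $g$ be the number of good tips. Starting from any other tip of $X$ and following its lane, we meet a shared slot in the same component of $\Gamma[A]$.

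Let $c_0$ be the number of components of $\Gamma[A]$ without tips. The frame edges of $\Theta$ form a forest on $A$ without isolated vertices. Each leaf of this forest is a tip or a slot with only one gate in $\Theta$, and such a slot is shared. Hence every component without tips contains at least two shared slots.

At most $|X|/4$ components contain tips. By Lemma 17(2),
$$|X|-g+2c_0\le2\kappa(A)\le2c_0+\frac{|X|}2+\frac{2\gamma|A|}{\log(Q/\sigma)}.$$
Therefore $|X|\le2g+4\gamma|A|/\log(Q/\sigma)$.

Sum this over all sets $S$. The numbers $|A|$ sum to at most $\lambda'$. Suppose that the lanes of two good tips had opposite literals in one junction. Their trees would meet there, so they would belong to the same set $S$, and both slots would be shared. Thus one assignment to the junctions satisfies the lanes of all good tips. By Lemma 17(1), there are at most $2\lambda/L$ of them. ∎

**Lemma 19.** *Every price vector has revenue $O(L^\varepsilon\log^3L\cdot W)$.*

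*Proof.* We use low-diameter decompositions [4]. For edge lengths $p$ and any $D>0$, there is a random edge set whose removal leaves components of diameter at most $D$ in the original metric. Each edge $e$ belongs to this set with probability $O(p_e\log m/D)$.

For $j=0,\dots,L$, take such a set $E_j$ with $D=q^{j+1}/L$. The **clusters of level $j$** are the components of $G-(E_j\cup\dots\cup E_L)$. These partitions become coarser as $j$ grows. Call a pair of partners of level $j$ **merged** if it lies in one cluster of level $j$ but not in one cluster of level $j-1$.

Buyers who pay at most a $1/L$ fraction of their budget contribute at most $W$ in total. Consider any other paying buyer of level $j$. Her endpoints lie in different clusters of level $j-1$. Her path meets $E_j\cup\dots\cup E_L$ with probability $O(L\log m/q)\le1/2$. Hence
$$\operatorname{rev}(p)\le W+2q^L\,\mathbb E[\text{number of merged pairs}].\tag{2}$$

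Fix the clusters. Assign each merged pair of level $j$ to a tip whose cluster of level $j-1$ has size no larger than the other tip's. This tip's cluster at least doubles in size at level $j$. Say that a tip is **charged** at level $j$ if at least three pairs of that level are assigned to it. The number of merged pairs is at most $2L\lambda$ plus $q$ times the number of charges.

A charge at level $j$ has **class** $i$ if the tip's cluster of level $j$ has size in $[2^i,2^{i+1})$. Because of the doubling, each tip has at most one charge in each class. The maximal clusters with size in this range are disjoint, and each charged tip lies in one of them with three partners.

If $2^{i+2}\le Q$, Lemma 18 bounds the number of charges of class $i$ by
$$\frac{4\lambda}L+\frac{4\gamma\lambda'}{\log Q-i-1}.$$
Since $\log Q=O(L\log L)$, these bounds sum to $O(\gamma\ell\lambda\log L)$. There are $O(\log(\lambda'/Q))=O(L^\varepsilon\log L)$ other classes, each with at most $\lambda$ charges.

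The total number of charges is thus $O(\lambda L^\varepsilon\log^3L)$. Substituting into (2) proves the lemma. ∎

### 6.3 Summing up

Lemmas 16 and 19 give a gap of $\Omega(L^{1-2\varepsilon}/\log^3L)$. For large $L$, this exceeds $(\log m)^{1-3\varepsilon}$. The construction takes time $2^{O(L\log L)}$, which is quasi-polynomial in $s$.

Given an algorithm with ratio $(\log m)^{1-3\varepsilon}$, we could compare the revenue of its output with the bound of Lemma 19. This would decide SAT with error probability at most $0.1$. Since $\varepsilon$ is arbitrary, Theorem 2 follows. ∎

## 7 Concluding remarks

Under the assumption of Theorem 2, the approximation threshold of tollbooth pricing on general graphs is $(\log m)^{1\pm o(1)}$. The lower-order factor remains open. Theorem 1 does not improve the ratios of [9, 12, 18] on their own graph classes, and Theorem 2 does not exclude a ratio of $O(\log m/\log\log m)$ on all graphs. It would also be interesting to derive Theorem 2 from $\mathrm P\ne\mathrm{NP}$, and to decide whether directed networks admit a ratio polylogarithmic in $m$.

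## A Omitted proofs and technical details

### A.1 Graph decomposition

**Proof of Lemma 3.** Start with the single bag $V$. We maintain that each adhesion set is a clique in the torsos of both its bags.

Suppose that the torso of a bag $\beta$ has a separator of size at most $k$. Take a minimum separator $S$, and a component $C$ of the torso minus $S$. Replace $\beta$ with the two adjacent bags $C\cup S$ and $\beta\setminus C$. Each old adhesion set is a clique, so it lies in one of the new bags. Attach the corresponding neighboring bag there.

By minimality, every vertex of $S$ has a neighbor in every component of the torso minus $S$. Hence $S$ is a clique in both new torsos. Old torso edges remain torso edges.

Count the nonadjacent pairs over all torsos. A split creates no such pair, duplicates none, and removes at least one. There are therefore fewer than $N^2$ splits. ∎

**Proof of Lemma 5.** Let $T$ be the tree from Lemma 3, with bags $\beta(c)$. We balance it in the standard way (compare [5]), processing subtrees $T'$ with at most two edges leaving them.

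If at most one edge leaves $T'$, let $c$ be a centroid of $T'$. Otherwise, consider the path in $T'$ between the ends of the two leaving edges, and let $c$ be its node closest to a centroid. Recurse on the components of $T'-c$.

Each component has at most two leaving edges. A component with more than half of the nodes has only one, so it is halved in the next step. The recursion depth is $O(\log N)$.

Let $U(T')$ be the set of vertices that occur only in bags of $T'$. The pieces are the components $K$ of the graphs $G[U(T')]$, with $X_K=K\cap\beta(c)$. A connected set avoiding $\beta(c)$ occurs in only one component of $T-c$. So the components of $G[K\setminus X_K]$ are pieces of the next depth. The set $\partial K$ lies in the adhesion sets of the edges leaving $T'$, which gives $|\partial K|\le2k$.

Call a component of $T-c$ *internal* if it is contained in $T'$. At most two components are not internal. Mark the adhesion sets between $c$ and these components. Also mark any $k+1$ vertices of $\beta(c)$, or all of them if there are fewer. Let $Y_K$ consist of $\partial K$ and the marked vertices of $Z_K$. It is nonempty and has at most $5k+1\le6k$ elements.

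A vertex $z\in Z_K\setminus Y_K$ is an own vertex, and it occurs only in $c$ and in internal components. Any component of $G-\beta(c)$ adjacent to $z$ therefore occurs in an internal component. It lies in $U(T')$, so it is a child of $K$, and its neighbors lie in one adhesion set. Every child adjacent to $z$ arises in this way, which proves property 2.

It also follows that all neighbors of $z$ in the torso of $\beta(c)$ are its neighbors in $H_K$. Suppose that a nonempty $D\subseteq Z_K\setminus Y_K$ had at most $k$ neighbors in this torso. At least $k+1$ marked vertices lie outside $D$, so these neighbors would separate $D$ from one of them. This contradicts Lemma 3 and proves property 1. ∎

### A.2 Tolls on a single piece

**Proof of Lemma 6.** We find at most $10k$ connected subgraphs of $G_K$ containing $\partial K$, such that each nonseparating vertex of $K$ is missed by one of them. The spine handles the vertices outside it. Each nonseparating branching vertex gets a subgraph of its own.

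Now consider a segment with inner vertices. Removing them splits the spine into two trees, both meeting $\partial K$. Give capacity one to the nonseparating inner vertices of the segment, and capacity two to all other vertices of $G_K$.

No single vertex of capacity one disconnects the two trees, so there is an integral flow of value two between them. Add each of its two paths, separately, to the two trees. Every nonseparating inner vertex is missed by one of the two resulting subgraphs. In total we use at most $1+(2k-1)+8k=10k$ subgraphs.

For each subgraph, let $R$ be the set of vertices of $K$ outside it. Under $(R,x)$ the subgraph is free, so the toll is transparent. Each component of $G[R]$ is adjacent to the subgraph, and each $v\notin K$ has a free path to $\partial K$. Hence the distance from $u\in R$ to $v$ is exactly $x$. ∎

**Proof of Lemma 8.** The edge sets priced in Definition 7 are disjoint. A path that starts at $z_i$ and leaves $R$ either uses a back edge or enters $F_1$. In the second case it enters each of $F_i,\dots,F_1$ through the corresponding priced set. In both cases it costs at least $x_i$.

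Following the segment from $z_i$ back to $z_1$ and then taking a front edge costs exactly $x_i$. Edges with no end in $R$ are free. This proves the first claim.

If $z_t$ does not separate $K$, any two vertices of $\partial K$ are joined by a simple path in $G_K-z_t$. Such a path can meet $R$ only by passing from $F_1$ to $z_1$ and straight back to $F_1$. Since $F_1$ is connected in $G_I$, this visit can be replaced with a path in $F_1$. The result avoids $R$ and is therefore free. ∎

### A.3 Keeping a piece connected

**Proof of Lemma 12.** Write $H=H_K$, and regard all vertices of $Y$ as sampled. Call a nonempty subset of $Z_K\setminus Y$ **stranded** if it has no sampled neighbor in $H$. By Lemma 5(1), any fixed such set is stranded with probability at most $\eta$.

Put $Z_0=Y$. Cut the given order into consecutive layers $Z_1,Z_2,\dots$ with $|Z_j|=24\cdot6^j|Y|$, where the last layer may be shorter. There are at most $\lceil\log N\rceil$ such layers. Let $H_j$ be the torso of $Z_0\cup\dots\cup Z_j$ in $H$.

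For $z\in Z_j$ and $1\le i\le j$, let $D_i(z)$ be the component of $z$ in $H[Z_i\cup Z_{i+1}\cup\cdots]$. Call $z$ **safe** if none of these sets is stranded. A vertex is unsafe with probability at most $\lceil\log N\rceil\eta\le\delta$.

Call $z\in Z_j$ **lonely** if it has no sampled neighbor in $H_j$. Its neighbors in $H_j$ are exactly the $H$-neighbors of its component in $H[\{z\}\cup Z_{j+1}\cup\cdots]$. So it is lonely with probability at most $\eta\le\delta$.

We build sets $Y=C_0\subseteq C_1\subseteq\cdots$ such that $C_j\setminus C_{j-1}\subseteq Z_j$ and $H_j[C_j]$ is connected. This holds for $j=0$ because $H$ is connected.

For $j\ge1$, each edge of $H_{j-1}$ expands to a path of $H_j$ with inner vertices in $Z_j$. Hence $C_{j-1}$ lies in one component $J_j$ of $H_j[C_{j-1}\cup Z_j]$. Let $S_j$ consist of $C_{j-1}$ and all vertices of $J_j\cap Z_j$ that are sampled, lonely or unsafe. We will choose $C_j\supseteq S_j$.

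We claim, by induction on $j$, that every safe $z\in Z_j$ lies in $J_j$. Let $y$ be any sampled neighbor of $D_j(z)$. It lies in a layer $Z_i$ with $i<j$. If $i\ge1$, then $y\in D_i(z)$, so $y$ is safe, and by induction $y\in S_i$. Thus $y\in C_{j-1}$ for every value of $i$. Such a $y$ exists, and a path to it through $D_j(z)$ shows that $z\in J_j$.

Next, $S_j$ dominates $J_j$. A vertex $z\in J_j\setminus S_j$ is safe and has a sampled neighbor $y$ in $H_j$. If $y\in Z_j$, then $y\in S_j$. Otherwise $y$ is a neighbor of $D_j(z)$, so $y\in C_{j-1}$ as above.

A dominating set of a connected graph extends to a connected set at most three times as large [11]. Indeed, while it is disconnected, two of its components can be joined by adding at most two vertices. Let $C_j$ be such an extension of $S_j$ in $J_j$. Then
$$\mathbb E|C_j|\le3\,\mathbb E|C_{j-1}|+9\delta|Z_j|\le3\,\mathbb E|C_{j-1}|+\tfrac12\,6^j|Y|.$$
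By induction, $\mathbb E|C_j|\le6^j|Y|$. Let $C$ be the last of these sets. It is connected in $H$.

A prefix of length at least $24|Y|$ that ends in layer $j$ has length at least $24\cdot6^{j-1}|Y|$. Its intersection with $C$ lies in $C_j$. This proves property 2.

For property 1, take $z\notin Y$ and fix $k$ of its neighbors in $H$. With probability at least $1-(k\lceil\log N\rceil+1)\eta=1-\delta$, one of them is sampled and all of those outside $Y$ are safe. The sampled one then lies in $C$. ∎

**Proof of Lemma 13.** Let $G'$ be the connected graph obtained after $j$ steps, and suppose that $h$ children have been deleted. Call the other $j-h$ processed children *kept*. Each kept child $A$ is a cut vertex of $G'$. Indeed, it separated two vertices of $Z_K$ when it was processed, and later deletions do not change this.

Let $Y$ be the union of $Y_K$ and the neighborhoods of the deleted children. By Lemma 5(2), $|Y|\le6k+kh$.

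Every component of $G'-A$ meets $Y$. Otherwise, its vertices in $Z_K$ form a nonempty set that avoids $Y$, meets $\partial A$, and has all its $H_K$-neighbors in $\partial A$. Then $|\partial A|\le k$ by Lemma 5(2), contradicting Lemma 5(1).

Take a minimal subtree of $G'$ containing $Y$. It contains every kept child. It has fewer than $|Y|$ branching vertices, which together with $Y$ cut it into fewer than $2|Y|$ paths. We show that each path has at most $k+1$ kept children as inner vertices.

Suppose that a path has at least $k+2$ of them, and let $A$ and $B$ be the first and the last. Removing $A$ splits the tree in two, so $G'-A$ has exactly two components, one for each part. The same holds for $B$.

Let $D$ be the set of vertices of $Z_K$ that lie on $B$'s side of $A$ and on $A$'s side of $B$. It avoids $Y$. It has at least $k+1$ elements, because children are nonadjacent. Both $\partial A$ and $\partial B$ meet $D$, so each has size at most $k$.

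The two components of $G'-A$ split $\partial A$ into two parts, one of which lies in $D$. Let $S_A$ be a part of size at most $k/2$, and define $S_B$ likewise. Put $D'=D\setminus(S_A\cup S_B)$, which is nonempty.

An edge of $H_K$ leaving $D$ must come from $A$ or $B$. If $D'$ meets $\partial A$, then $S_A$ is the part of $\partial A$ outside $D$. The same holds for $B$. So all neighbors of $D'$ lie in $S_A\cup S_B$, a set of size at most $k$. This contradicts Lemma 5(1).

We conclude that
$$j-h\le(2k+3)|Y|\le5k(6k+kh).$$
Hence $j\le30k^2+6k^2h$. For $j\ge60k^2$ this gives $h\ge j/(12k^2)$. ∎

### A.4 Hardness of approximation

**Proof of Lemma 15.** Take the verifier with $\zeta=2^{-f^2}$, and suppose it has $R$ random strings. Write one conjunction for each random string and each accepting assignment to the positions queried. There are at most $2^{2f}R$ conjunctions. A proof accepted with probability $a$ satisfies exactly $aR$ of them.

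If there are fewer than $R/2$ conjunctions, reject. Otherwise, the largest satisfiable fraction is at least $\alpha=2^{-2f-1}$ for satisfiable instances, and at most $2^{2-f^2}$ for unsatisfiable ones. Choose the constant $f$ so that $2^{2-f^2}\le\alpha^{1/\varepsilon}$.

Take $r=\lceil\varepsilon\log L/\log(1/\alpha)\rceil$ copies of this system on disjoint variables. Form all conjunctions that combine one member from each copy. The largest satisfiable fraction is raised to the power $r$. It becomes at least $\alpha L^{-\varepsilon}$ or at most $1/L$, respectively. The new system has size $s^{O(\log L)}$, and each conjunction has $O(\log L)$ literals. ∎

**Proof of Lemma 17.** For property 1, fix a truth value for each of the $tQ$ pairs of a variable and a label. Choosing a random label for every variable gives a random assignment to the variables. Hence the expected number of satisfied lanes is at most $\lambda/L$.

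Lanes are independent. By Hoeffding's inequality, more than $2\lambda/L$ of them are satisfied with probability at most $e^{-2\lambda/L^2}$. Since $tQ\le\lambda/L^2$, a union bound over the $2^{tQ}$ choices gives failure probability $o(1)$.

For property 2, let $\nu=|V(\Gamma)|\le(\ell+3)\lambda$. The degrees of $\Gamma$ are at most $\Delta=Lq$. Put
$$\gamma=\log(400\Delta^2\nu/Q)=O(L^\varepsilon\log L).$$

A set $A$ with $v$ vertices and $c$ components is determined by one vertex in each component, the sizes of the components, and a traversal of a spanning tree of each. There are therefore at most $(e\nu/c)^c\,2^v\Delta^{2v}$ such sets.

Reveal the labels of the slots of $A$ one at a time. Each slot joins the junction of an earlier one with probability at most $v/Q$. So for $v\le Q/2$ and any $x\ge0$,
$$\Pr[\kappa(A)\ge x]\le2^v(v/Q)^x.$$

Take $x=c+\gamma v/\log(Q/v)$. Using $(ev/c)^c\le e^v$ and $\nu\ge Q$, the expected number of violating sets with parameters $v$ and $c$ is at most
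$$\Bigl(\frac{e\nu v}{cQ}\Bigr)^c(4\Delta^2)^v\,2^{-\gamma v}\le\Bigl(\frac{4e\Delta^2\nu}{Q}\Bigr)^v2^{-\gamma v}\le0.03^v.$$
The sum over all $v\ge1$ and $c\le v$ is less than $0.04$. ∎
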